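# A minimal Turing degree with no strong minimal cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yates asked whether every minimal Turing degree has a strong minimal cover. We show that the answer is no. There is a hyperimmune-free minimal degree $\mathbf a$ with the cupping property: every $\mathbf b>\mathbf a$ is the join of $\mathbf a$ with a degree strictly below $\mathbf b$. There are continuum many such degrees, and one of them satisfies $\mathbf a''=\mathbf 0''$.

## 1. Introduction

A degree $\mathbf b$ is a *strong minimal cover* of $\mathbf a$ if the degrees strictly below $\mathbf b$ are exactly the degrees $\le\mathbf a$. The minimal degrees are the strong minimal covers of $\mathbf 0$. Yates asked whether this step can always be repeated:

> Does every minimal degree have a strong minimal cover?

Lewis [10] describes this as one of the longstanding problems of degree theory. A degree $\mathbf a$ has the *cupping property* if for every $\mathbf b>\mathbf a$ there is $\mathbf c<\mathbf b$ with $\mathbf a\vee\mathbf c=\mathbf b$. Such a degree has no strong minimal cover.

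### Previous results

Several classes of degrees are known to have strong minimal covers.

* Every c.e. traceable degree has one (Ishmukhametov [6]). By Franklin, Greenberg, Stephan and Wu [5], these are exactly the degrees all of whose members are anti-complex.
* Every hyperimmune-free degree that is not fixed-point-free has one (Lewis [10]). However, fixed-point-free minimal degrees exist (Kumabe and Lewis [9]; see [7, 11] for stronger forms).
* Some fixed-point-free minimal degrees have one (Cai, Greenberg and McInerney [3]).
* Every 2-random degree has one (Barmpalias and Lewis [2]).

In the other direction, the cupping property holds for array noncomputable degrees (Downey, Jockusch and Stob [4]) and for PA degrees (Kučera; see [10, §3]). The latter result gives hyperimmune-free degrees with no strong minimal cover. No degree in either class is minimal. See [1] for further background.

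### New results

**Theorem A.** *There is a hyperimmune-free minimal degree $\mathbf a$ with the cupping property. In particular, $\mathbf a$ has no strong minimal cover. There are continuum many such degrees, and one of them satisfies $\mathbf a''=\mathbf 0''$.*

The degree is that of a tree.

**Theorem B.** *There is a computably bounded tree $T\subseteq\omega^{<\omega}$, in which every node has exactly two children, such that:*

1. *$T$ has minimal and hyperimmune-free degree;*
2. *for every path $z$ of $T$, we have $T\le_T z$ if and only if $z\le_T T$.*

*There are continuum many such trees, and one of them satisfies $T''\equiv_T\emptyset''$.*

*Proof of Theorem A from Theorem B.* Let $X>_T T$. Let $z$ be the path that takes the left or right child at step $n$ according to $X(n)$. Then $z\oplus T\equiv_T X$, so $z\not\le_T T$. By (2), $z$ does not compute $T$. Hence $z<_T X$. ∎

Since $\mathbf a$ is minimal, this proof also gives $\mathbf a\wedge\deg z=\mathbf 0$. Thus $\mathbf a$ has a complement in every interval $[\mathbf 0,\mathbf b]$ with $\mathbf b>\mathbf a$.

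### Method

Coding into a perfect tree whose paths do not compute the tree is the method of Lewis's proof of Kučera's theorem [10, §3]. We allow the $T$-computable paths to be exceptions, and we use these paths to obtain minimality. We arrange that:

* every noncomputable $Y\le_T T$ enumerates infinitely many nodes of $T$;
* any enumeration of infinitely many nodes of $T$ computes $T$ or a path of $T$;
* every $T$-computable path computes $T$, and no other path does.

The construction is by forcing. Small sets of forbidden extensions are borrowed from bushy-tree forcing [7, 9]. Finite blocks with norms are in the spirit of creature forcing [12]. The proof of Theorem B is self-contained.

## 2. Finite combinatorics

### Trees and configurations

A computable sequence of integers $q_n\ge2$ will be chosen in Lemma 5. A *node* is a finite string $\sigma$ with $\sigma(i)<q_i$ for all $i<|\sigma|$. A *tree* is a nonempty set of nodes, closed under initial segments, in which every member has exactly two children.

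Write $T_n$ for the set of nodes of $T$ of length $n$. A set of this form is a *configuration of level $n$*. It has $2^n$ elements. Write $a\preceq b$ if $a=T_n$ and $b=T_{n'}$ for some tree $T$ and some $n\le n'$. A set of configurations is *open* if it is closed upward under $\preceq$. Put
$$s(n)=2^n+\text{the number of configurations of level }n .$$
This function is nondecreasing, and $s(n)$ depends only on $q_0,\dots,q_{n-1}$.

A Turing functional on trees is presented as a computable monotone map $a\mapsto\Phi^a\in\omega^{<\omega}$, with $\Phi^T=\bigcup_n\Phi^{T_n}$. Functionals $\rho\mapsto\Gamma^\rho$ on nodes are treated in the same way. The equation $\Gamma^z=T$ means that $\Gamma^z(n)$ is the code of $T_n$ for every $n$.

### Blocks

A *down-set* is a nonempty family of sets closed under subsets. It need not be closed under unions.

A *block* from level $l$ to level $l'>l$ consists of the following finite data.

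* A nonempty set of configurations of level $l$, called *sources*.
* For each source $a$, a set $F(a)\subseteq a$ of *free* nodes.
* For each source $a$, a set $D_a$ of configurations of level $l'$ extending $a$, called *successors*, and a down-set of subsets of $D_a$, called *obstacles*.
* For each node $\sigma$ of length $l$, a down-set $\mathcal N_\sigma$ of subsets of
$$X_\sigma=\{\rho\supseteq\sigma:\rho\text{ is a node of length }l'\}.$$
Its members are called *null*, and $\mathcal N=(\mathcal N_\sigma)_\sigma$ is the *null system*.

Note that $\mathcal N_\sigma$ is shared by all sources containing $\sigma$.

A null system is *$m$-proper* if no $X_\sigma$ is a union of $m$ null sets. A set $Z$ of configurations is *$m$-large at $a$* if the following holds:

> For all non-null sets $S_\sigma\subseteq X_\sigma$ ($\sigma\in F(a)$) and any $m$ obstacles at $a$, there is $b\in D_a\cap Z$, outside those obstacles, with $b\cap X_\sigma\subseteq S_\sigma$ for all $\sigma\in F(a)$.

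Largeness at $a$ depends only on the components $\mathcal N_\sigma$ with $\sigma\in F(a)$. It is preserved when these components are enlarged. Inclusion between null systems is always meant componentwise.

A block has *norm $m$* if its null system is $m$-proper and $D_a$ is $m$-large at every source $a$. It then has every smaller positive norm. Put $\mu(r)=2^{2^r}$, so that $\mu(r+1)=\mu(r)^2$. A block has *rank $r$* if it has norm $\mu(r)$.

A *refinement* of a block is obtained by enlarging the null system and shrinking the sets $D_a$. Its obstacles are the old obstacles contained in the new $D_a$. Sources and free nodes do not change.

**Lemma 1.** *Suppose a block has norm $L(K+1)$, where $K,L\ge1$, and $\sigma$ is free in some source. Then $X_\sigma$ has $L$ pairwise disjoint subsets, none of which is a union of $K$ null sets.*

*Proof.* Every successor of that source has at least two nodes in $X_\sigma$. So, by largeness, singletons in $X_\sigma$ are null. A minimal set that is not a union of $K$ null sets is therefore a union of $K+1$ null sets. By properness we can remove such a set from $X_\sigma$ successively $L$ times. ∎

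**Lemma 2 (partition).** *Let $m\ge2$. Suppose $\mathcal N$ is $m^2$-proper and $Z_0\cup Z_1$ is $m^2$-large at $a$ for $\mathcal N$. Then there is an $m$-proper $\mathcal N'\supseteq\mathcal N$ for which $Z_0$ or $Z_1$ is $m$-large at $a$.*

*Consequently, if a block has rank $r\ge p-1$ and $D_a$ is covered by $p$ sets, then it has a refinement of rank $r-p+1$ in which $D_a$ is contained in one of them.*

*Proof.* For $\sigma\in F(a)$, replace $\mathcal N_\sigma$ by the family of unions of $m$ of its members. The resulting system is $m$-proper. If $Z_0$ is $m$-large for it, we are done.

Otherwise, fix sets $S_\sigma$ and $m$ obstacles witnessing the failure. No $S_\sigma$ is a union of $m$ members of $\mathcal N_\sigma$. For $\sigma\in F(a)$ put
$$\mathcal N'_\sigma=\{N\subseteq X_\sigma:N\cap S_\sigma\in\mathcal N_\sigma\},$$
and leave the other components unchanged. This system is $m$-proper and contains $\mathcal N$.

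Given sets $S'_\sigma\notin\mathcal N'_\sigma$ and $m$ further obstacles, apply the hypothesis to the sets $S_\sigma\cap S'_\sigma$ and all $2m\le m^2$ obstacles. The resulting successor cannot lie in $Z_0$, so it lies in $Z_1$.

The last assertion follows by iteration. ∎

### Composition

Blocks $\beta,\gamma$ are *consecutive* if every successor in $\beta$ is a source of $\gamma$ and freeness is inherited: for $b\in D_a$, every node of $b$ extending a member of $F(a)$ belongs to $F(b)$.

The *composite* $\beta\gamma$ has the sources and free nodes of $\beta$. The successors of $a$ are the $\gamma$-successors of its $\beta$-successors. A set $N$ of extensions of $\sigma$ is null in $\beta\gamma$ if
$$\{\rho\in X^\beta_\sigma:N\cap X^\gamma_\rho\text{ is not null in }\gamma\}$$
is null in $\beta$. A set $O$ of successors of $a$ is an obstacle in $\beta\gamma$ if
$$\{b\in D_a^\beta:O\cap D_b^\gamma\text{ is not an obstacle in }\gamma\}$$
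is an obstacle in $\beta$. We call the two displayed sets the *projections* of $N$ and $O$.

Directly from the definitions, composition is associative, and a composite of refinements is a refinement of the composite.

**Lemma 3.** *If consecutive blocks have norm $m$, so does their composite.*

*Proof.* Given $m$ null sets above $\sigma$, choose $\rho$ outside their projections. Their parts above $\rho$ are null, so they do not cover $X_\rho^\gamma$. This proves properness.

Now take non-null sets $S_\sigma$ ($\sigma\in F(a)$) and $m$ obstacles. Choose $b\in D_a^\beta$ outside the projections of the obstacles, such that its nodes above each $\sigma\in F(a)$ lie in the projection of $S_\sigma$. Each such node $\rho$ is free in $b$, and $S_\sigma\cap X^\gamma_\rho$ is non-null. Apply largeness at $b$ to these sets and to the parts of the obstacles above $b$. At any other free node $\rho$ of $b$, use all of $X^\gamma_\rho$. ∎

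### Passing through an unavoidable set

A set $C$ is *$t$-unavoidable at $a$* if the following holds:

> For any $t$ obstacles at $a$, and any sets $N_\sigma\subseteq X_\sigma$ ($\sigma\in F(a)$) each of which is a union of $t$ null sets, some $b\in D_a\cap C$ lies outside the obstacles and is disjoint from every $N_\sigma$.

This only lets us stay out of a few null sets, whereas largeness lets us stay inside arbitrary non-null sets. The next lemma converts the first property into the second. The idea is to enter $C$ during one block out of many, and to use the other blocks to steer.

**Lemma 4.** *Let $\beta_1,\dots,\beta_d$ be consecutive, with $\beta_i$ going from level $n_{i-1}$ to level $n_i$. Suppose*
$$d=2^{n_0}m,\qquad t=m(1+2^d).$$
*Suppose each $\beta_i$ has norm $2t$, and the open set $C$ is $t$-unavoidable at every source of every $\beta_i$. Then $\beta_1\cdots\beta_d$ has a refinement of norm $m$ all of whose successors lie in $C$.*

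*Proof.* In this proof, the *children* of a node of length $n_{h-1}$ are its extensions of length $n_h$.

Let $S$ be a set of nodes of length $n_d$. Call $S$ *positive* at a node of length $n_d$ if that node belongs to $S$. Recursively, call $S$ positive at a node of length $n_{h-1}$ if it is positive at a non-null set of its children. At length $n_0$, this is non-nullity in the composite.

For $\rho$ of length $n_{h-1}$ and $h\le i\le d$, define "$S$ is *$i$-flexible* at $\rho$" as follows.

* If $i=h$, the children at which $S$ is not positive form a union of $t$ null sets.
* If $i>h$, the children at which $S$ is $i$-flexible form a non-null set.

Flexibility is monotone in $S$. It implies positivity, because the blocks are $(t+1)$-proper.

For $|\sigma|=n_0$, declare $S\subseteq X_\sigma$ *newly null* if it fails to be $i$-flexible at $\sigma$ for at least $m$ indices $i$. This enlarges the null system of the composite. We show that $C$ is $m$-large for the new system and that the new system is $m$-proper.

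*Largeness.* Take sets $S_\sigma$ ($\sigma\in F(a)$) that are not newly null, and $m$ obstacles. Since $|F(a)|(m-1)<d$, there is one index $i$ such that every $S_\sigma$ is $i$-flexible at $\sigma$.

Extend $a$ one block at a time. At each step avoid the projections of the remaining parts of the $m$ obstacles, as in Lemma 3. Treat the nodes above each $\sigma\in F(a)$ as follows.

* Before block $i$, use largeness to keep $S_\sigma$ $i$-flexible at all these nodes.
* In block $i$, use unavoidability to enter $C$ while keeping $S_\sigma$ positive at all these nodes.
* After block $i$, use largeness to keep $S_\sigma$ positive at all these nodes.

The final configuration lies in $C$, avoids the obstacles, and has all its nodes above $\sigma$ in $S_\sigma$.

*Properness.* Suppose $X_\sigma=S_1\cup\dots\cup S_m$. For $\rho\supseteq\sigma$ of length $n_h$, put
$$I(\rho)=\{j:S_j\text{ is positive at }\rho\}.$$
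This set is nonempty by Lemma 3. By downward induction on $h$, we attach to $\rho$ a pair $(j,J)$ such that
$$j\in I(\rho),\qquad J\subseteq\{h+1,\dots,d\},\qquad |J|<|I(\rho)|,$$
and $S_j$ is $i$-flexible at $\rho$ for every $i\in\{h+1,\dots,d\}\setminus J$. There are at most $m2^d=t-m$ possible pairs.

For $h=d$, take any $j\in I(\rho)$ and $J=\emptyset$. Now let $|\rho|=n_{h-1}$. The children $\rho'$ with $I(\rho')\not\subseteq I(\rho)$ form a union of $m$ null sets. There are two cases.

*Case 1: the children with $I(\rho')\ne I(\rho)$ form a union of $t$ null sets.* By $2t$-properness, the children with $I(\rho')=I(\rho)$ do not form such a union. So a non-null set of them carries the same pair $(j,J)$. Attach this pair to $\rho$. The case hypothesis gives $h$-flexibility. The non-null set gives flexibility for the required indices $i>h$.

*Case 2: otherwise.* The children with $I(\rho')\subsetneq I(\rho)$ are not a union of $t-m$ null sets. So a non-null set of them carries the same pair $(j,J)$. Attach $(j,J\cup\{h\})$ to $\rho$. The strict inclusion gives the bound on its size.

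At $\sigma$ we obtain $|J|<m$, so $S_j$ is not newly null. ∎

## 3. The forcing

### Systems and conditions

A *system* $P$ is a computable infinite sequence of consecutive blocks, with constants $c,w$, satisfying the following.

1. The first block has a single source, the *stem*. The sources of each later block are exactly the successors in the preceding block. We call all these sources the *configurations of $P$*, and their levels the *levels of $P$*.
2. Every level $l$ of $P$ is at least $c$, and the block starting at $l$ has rank
$$r_c(l)=(l-c)s(l)^3 .$$
3. Every configuration of $P$ has at most $w$ non-free nodes.

For levels $l<l'$ of $P$, let $P[l,l']$ be the composite of the blocks between them. It has rank $r_c(l)$ by Lemma 3. Let $P|a$ be the restriction of $P$ to the configurations extending $a$.

A set $G$ of configurations of $P$ is *$P$-good* if $D_a\setminus G$ is an obstacle for every $a\in G$. Every member of a good set has a successor in that set. Moreover, for $a\in G$ of level $l$, the successors outside $G$ form an obstacle in every refinement of every $P[l,l']$. This follows by induction from the definition of composition.

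An open set $C$ is *$P$-small at $a$* if some $P$-good set contains $a$ and is disjoint from $C$. For decidable $C$ this is a $\Pi^0_1$ property, by compactness.

A *condition* is a pair $(P,B)$, where $P$ is a system and $B$ is a decidable open set that is $P$-small at the stem. Its class is
$$[P,B]=\{T:\ T_l\text{ is a configuration of }P\text{ for every level }l\text{ of }P,\text{ and no }T_n\text{ is in }B\}.$$
This is a nonempty computably bounded $\Pi^0_1$ class.

A condition $(Q,C)$ *extends* $(P,B)$ if $[Q,C]\subseteq[P,B]$. The extension is *conservative* if, in addition, every configuration of $Q$ is a configuration of $P$ with the same free nodes. We use three conservative operations.

**Advancing.** If $B$ is $P$-small at $a$, pass to $(P|a,B)$. Such $a$ exist at all levels of $P$. At the start of each extension argument we tacitly advance until the level of the stem exceeds $c$.

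**Regrouping.** Choose computably an increasing sequence of levels of $P$, starting at the stem. Between successive chosen levels $l<l'$, choose computably a refinement of $P[l,l']$ of rank $r_{c+1}(l)$. Discard the sources that cannot be reached from the stem. The result is a system, and $B$ remains small by the observation on good sets above.

**Adding obstacles.** Define a system $P^+$ with the same configurations and free nodes as $P$. In the block starting at level $l$, put $u=\mu(r_c(l)-2)$, so that the block has norm $u^4$. The new null sets are the unions of $u^3$ old null sets. The new obstacles at $a$ are the subsets of sets of the form
$$O_1\cup\dots\cup O_u\cup\{b\in D_a:b\cap N_\sigma\ne\emptyset\text{ for some }\sigma\in F(a)\},$$
where the $O_i$ are old obstacles and each $N_\sigma$ is a union of $u$ old null sets.

The new block has norm $u$. Properness is immediate. For largeness, $u$ new obstacles involve $u^2$ old obstacles and $u^2$ old null sets at each free node. Removing those null sets from a set that is non-null in the new sense leaves a set that is non-null in the old sense, since $u^2+1\le u^3$. Now apply the old largeness.

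Thus $P^+$ is a system with constant $c+1$. If $C\supseteq B$ is decidable, open and $P^+$-small at $a$, then $(P^+|a,C)$ is a conservative extension of $(P,B)$.

### The initial condition

**Lemma 5.** *The numbers $q_n$ and a system $P_0$ with all nodes free can be chosen so that the following holds. If $T\in[P_0,\emptyset]$ and $Y$ enumerates an infinite subset of $T$, then $Y$ computes $T$ or a path of $T$.*

*Proof.* Suppose $q_0,\dots,q_{n-1}$ have been chosen. Let $V$ be the number of nodes of length $n$, and $N$ the number of configurations of level $n$. Put $M=\mu(r_0(n))$ and $K=2^{n+1}$. We take $q_n=2uM$ for a large prime $u\ge K$.

We want a colouring $\pi_n$ of the unordered pairs of distinct nodes of length $n+1$, whose colours are the configurations of level $n$, such that:

> Any $K$ pairwise disjoint sets of $u$ nodes have, for each colour $a$, a transversal all of whose pairs have colour $a$.

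Colour the pairs independently and uniformly. Identify each of the $K$ sets with $\mathbb Z/u\mathbb Z$. No two of the $u^2$ transversals $(x+iy)_{i<K}$ share a pair. By the union bound, the probability that the property fails is at most
$$N(K+1)^{2uMV}\exp\!\big(-u^2N^{-K^2}\big).$$
This is less than $1$ for large $u$. So suitable $u$ and $\pi_n$ can be found by search.

Define a block from $n$ to $n+1$ with all configurations of level $n$ as sources and all nodes free. The successors of $a$ are its extensions all of whose pairs have colour $a$. The only obstacle is $\emptyset$. A set is null if it has fewer than $2u$ elements. This null system is $M$-proper. Every non-null set contains two disjoint sets of size $u$, so the property of $\pi_n$ gives largeness. Discarding unreachable sources yields $P_0$, with $c=w=0$.

Let $T\in[P_0,\emptyset]$. If $\sigma,\tau\in T$ are incomparable and $n+1=\min(|\sigma|,|\tau|)$, then
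$$\pi_n\big(\sigma{\upharpoonright}(n+1),\tau{\upharpoonright}(n+1)\big)=T_n .$$
So if $Y$ enumerates incomparable pairs with arbitrarily large minimum length, then $Y$ computes $T$. Otherwise, the sufficiently long enumerated nodes form a chain, and $Y$ computes its union. ∎

### Deciding totality

**Lemma 6.** *Let the stem of $P$ have level greater than $c$. Let $C$ be an open set, not necessarily decidable, that is $P^+$-small at no configuration of $P$. Then for every level $l$ of $P$, some $P[l,l']$ has a refinement of rank $r_c(l)$ all of whose successors lie in $C$.*

*Proof.* Put $m=\mu(r_c(l))$. Choose a level $n_0>l$ so large that $d=2^{n_0}m$ and $t=m(1+2^d)$ satisfy
$$t\le\mu(r_c(n_0)-2).$$
This is possible because $r_c(n_0)\ge2^{3n_0}$.

Let $a$ be a configuration of $P$ of level $n\ge n_0$. We claim that $C$ is $t$-unavoidable at $a$ in $P[n,n']$ for all sufficiently large levels $n'$.

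Suppose obstacles $O^i$ and null sets $N^i_\sigma$ ($1\le i\le t$, $\sigma\in F(a)$) witness failure for $n'$. Let $G_{n'}$ consist of the configurations $b\succeq a$ of $P$, of levels $h\le n'$, such that in $P[h,n']$:

* the part of each $O^i$ above $b$ is an obstacle;
* for $\sigma\in F(a)$ and $\rho\in b$ extending $\sigma$, the part of each $N^i_\sigma$ above $\rho$ is null.

For $h=n'$, these clauses mean $b\notin O^i$ and $\rho\notin N^i_\sigma$.

We have $a\in G_{n'}$. If $b\in G_{n'}$ has level below $n'$, its successors in $P$ outside $G_{n'}$ form a $P^+$-obstacle, by the definition of composition and the choice of $t$. Hence every member of $G_{n'}$ extends to a member of level $n'$. Such a member is outside $C$, so $G_{n'}\cap C=\emptyset$.

If failure occurred for infinitely many $n'$, a subsequence of the sets $G_{n'}$ would converge pointwise. The limit would be a $P^+$-good set containing $a$ and disjoint from $C$. This proves the claim.

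Each level has finitely many configurations. So we can choose $n_0<n_1<\dots<n_d$ such that Lemma 4 applies to the blocks $P[n_{i-1},n_i]$, which have norm $t^4\ge2t$. Compose $P[l,n_0]$ with the resulting refinement. ∎

**Lemma 7.** *For every functional $\Phi$, every condition has a conservative extension on whose class $\Phi$ is either everywhere total or nowhere total.*

*Proof.* Put $C_n=B\cup\{a:|\Phi^a|\ge n\}$. If some $C_n$ is $P^+$-small at some $a$, take $(P^+|a,C_n)$.

Otherwise, regroup $P$ so that all successors in the $n$th new block lie in $C_n$. The required blocks exist by Lemma 6. Their properties are decidable, so they can be found by search. A tree in the resulting class meets every $C_n$ and avoids $B$, so $\Phi$ is total on it. ∎

## 4. Three extension lemmas

### Noncomputable reducts find nodes

**Lemma 8.** *Let $\Phi$ be $\{0,1\}$-valued and total on $[P,B]$. There is a conservative extension such that either $\Phi^T$ is computable for every $T$ in its class, or $\Phi^T$ enumerates an infinite subset of $T$ for every $T$ in its class.*

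*Proof.* For $y\in2^\omega$, put
$$C_y=B\cup\{a:\Phi^a\text{ is not an initial segment of }y\}.$$

First suppose some $C_y$ is $P^+$-small at some $a$. For this $a$, the set of such $y$ is a $\Pi^0_1$ class, by compactness. It has only one member. Indeed, if good sets $G,G'$ witness this for $y,y'$, then norm $2$ lets us extend $a$ forever inside $G\cap G'$. This gives $T\in[P,B]$ with $y=\Phi^T=y'$. Hence $y$ is computable, and $(P^+|a,C_y)$ is a condition forcing $\Phi^T=y$.

From now on, assume that no $C_y$ is $P^+$-small anywhere.

Fix a level $l$ of $P$. A *candidate* is a refinement $\beta$ of some $P[l,l']$. Its *prolongations* are the candidates $\beta P[l',l'']$. Prolongation preserves any rank $r\le r_c(l)$.

Sources $a,b$ are *separated* in a candidate if $\Phi^{a'}$ and $\Phi^{b'}$ are incomparable for all $a'\in D_a\setminus B$ and $b'\in D_b\setminus B$. Separation persists under prolongation and refinement. We seek a candidate of rank $r_{c+1}(l)$ with the following property.

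$(*)$ *For every source $a$, some node of $a$ belongs to every source that is not separated from $a$.*

For clopen $U\subseteq2^\omega$, define the open set
$$Z(U)=B\cup\{b:[\Phi^b]\subseteq U\},$$
where $[\eta]$ is the set of infinite binary extensions of $\eta$. If finitely many clopen sets $U_i$ cover $2^\omega$, then the sets $Z(U_i)$ cover all configurations of $P$ of sufficiently high level. This follows from totality and compactness.

Let $\beta$ be a candidate of rank $r$, where $2^l+3\le r\le r_c(l)$. Suppose $(*)$ fails at $a$. We show how to separate one more pair of sources while losing at most $2^l+3$ in rank.

*Step 1: two incompatible options at $a$.* Call a clopen set $U$ *attainable* if some prolongation of $\beta$ has a refinement of rank $r-2$ with $D_a\subseteq Z(U)$. All longer prolongations then have such a refinement too. Two facts hold.

* If three clopen sets cover $2^\omega$, one of them is attainable. This follows from Lemma 2.
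* For every $y$, the complement of some $[y{\upharpoonright}n]$ is attainable. To see this, compose $\beta$ with a block given by Lemma 6 for $C_y$, and take $n$ larger than the lengths of the finitely many outputs.

We claim that some $U$ and its complement are both attainable. Suppose not. Since $2^\omega$ is attainable, $\emptyset$ is not. If the complement of $[\eta]$ is not attainable, the first fact shows that some $[\eta i]$ is attainable. Then the complement of $[\eta i]$ is not attainable. Starting from the empty string, we build a real $y$ contradicting the second fact.

Fix such a $U$, and put $Z_0=Z(U)$ and $Z_1=Z(2^\omega\setminus U)$. Replace $\beta$ by a sufficiently long prolongation. Then $Z_0\cup Z_1$ contains all successors of all sources. There are also $\mu(r-2)$-proper null systems $\mathcal N^0,\mathcal N^1$, containing that of $\beta$, such that $Z_e$ is $\mu(r-2)$-large at $a$ for $\mathcal N^e$.

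In the next two steps, every null system contains that of $\beta$. So $Z_0\cup Z_1$ stays large at every source. The words "large" and "proper" refer to the current rank, which starts at $r-2$ and drops by one at each use of Lemma 2. Mixing the components of proper systems gives a proper system.

*Step 2: the options need differ at only one node.* We find $\sigma\in a$ and proper systems $\mathcal M^0,\mathcal M^1$, equal except possibly at $\sigma$, such that $Z_e$ is large at $a$ for $\mathcal M^e$.

List $F(a)$ as $\sigma_1,\dots,\sigma_f$, and start with $\mathcal M=\mathcal N^0$. Before round $i$, the set $Z_0$ is large at $a$ for $\mathcal M$, and $\mathcal M_{\sigma_j}\supseteq\mathcal N^1_{\sigma_j}$ for all $j<i$.

In round $i$, take $\mathcal M$ with its $\sigma_i$-component replaced by $\mathcal N^1_{\sigma_i}$. Apply Lemma 2 to this system at $a$, obtaining $\mathcal M'$.

* If $Z_0$ is large for $\mathcal M'$, continue with $\mathcal M'$ in place of $\mathcal M$.
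* Otherwise $Z_1$ is large for $\mathcal M'$. Put $\sigma=\sigma_i$ and $\mathcal M^1=\mathcal M'$. Let $\mathcal M^0$ be $\mathcal M'$ with its $\sigma$-component replaced by $\mathcal M_\sigma$. Then $\mathcal M^0\supseteq\mathcal M$, so $Z_0$ is large for $\mathcal M^0$, and we stop.

If all rounds finish without stopping, the final $\mathcal M$ contains $\mathcal N^1$ on $F(a)$. Both $Z_0$ and $Z_1$ are then large for it. Take $\mathcal M^0=\mathcal M^1=\mathcal M$ and any $\sigma\in a$.

*Step 3: separating a pair.* Since $(*)$ fails at $a$, there is a source $b$ with $\sigma\notin b$ that was not separated from $a$ in the candidate we started with. Apply Lemma 2 at $b$ to $\mathcal M^0$. We obtain a larger system for which some $Z_e$ is large at $b$.

Replace its $\sigma$-component by $\mathcal M^{1-e}_\sigma$. Since $\sigma\notin b$, the set $Z_e$ remains large at $b$. The system now contains $\mathcal M^{1-e}$, so $Z_{1-e}$ is large at $a$. Use this system, and replace $D_a$ and $D_b$ by $D_a\cap Z_{1-e}$ and $D_b\cap Z_e$. The resulting refinement separates $a$ and $b$. The loss of rank is at most $2+f+1\le2^l+3$.

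*Conclusion.* There are at most $s(l)^2/2$ pairs of distinct sources, and $2^l+3\le2s(l)$. Start with the block of $P$ at level $l$, and repeat Steps 1–3 while $(*)$ fails. The total loss is at most $s(l)^3\le r_c(l)$. So a candidate of rank $r_{c+1}(l)$ satisfying $(*)$ exists. We can find one by search, uniformly in $l$. Regroup $P$ using these candidates.

Let $T$ be in the resulting class, and put $Y=\Phi^T$. For the new block starting at level $l$, the oracle $Y$ computes the set
$$E_l=\{b:\ b\text{ is a source and }\Phi^{b'}\subset Y\text{ for some }b'\in D_b\setminus B\}.$$
This set contains $T_l$, and none of its members is separated from $T_l$. By $(*)$, the intersection $\bigcap E_l$ is a nonempty subset of $T_l$. Hence $Y$ enumerates infinitely many nodes of $T$. ∎

### Diagonalizing above free nodes

**Lemma 9.** *Given a condition and a functional $\Gamma$, there is a conservative extension with the following property. For every $T$ in its class, and every path $z$ of $T$ through a free node of the original stem, $\Gamma^z\ne T$.*

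*Proof.* Freeness is inherited, so we may advance first. Assume that the stem $a$ has $k\ge w+4$ nodes. Let $l'$ be the next level of $P$. Fix a good set $G$ that contains $a$ and avoids $B$. Call a node *relevant* if it extends a free node of $a$.

Choose distinct $\sigma_0,\sigma_1\in F(a)$. The first block has norm $\mu(k^3)\ge k(k^2+2)$. By Lemma 1, for $e=0,1$ there are pairwise disjoint sets
$$S_{e,1},\dots,S_{e,k}\subseteq X_{\sigma_e},$$
none of which is a union of $k^2+1$ null sets. A successor $b$ of $a$ has *type* $(i,j)$ if $b\cap X_{\sigma_0}\subseteq S_{0,i}$ and $b\cap X_{\sigma_1}\subseteq S_{1,j}$. It has at most one type.

For each of the $k^2$ types $p$, let $U_p$ be the set of nodes $\rho$ such that $\Gamma^\rho(l')$ is defined and codes a successor of $a$ of type $p$. These sets are decidable, closed under extension, and pairwise disjoint.

Suppose $|\rho|=n$ is a level of $P$. Call $p$ *forceable at $\rho$* if, for some level $n'>n$, the extensions of $\rho$ of length $n'$ in $U_p$ form a non-null set in $P[n,n']$. The same then holds for all larger levels. The definition of composition gives:

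$(\dagger)$ *If $p$ is not forceable at $\rho$, then for each level $n'>n$, the extensions of $\rho$ of length $n'$ at which $p$ is forceable form a null set in $P[n,n']$.*

Indeed, if that set were non-null, a common witnessing level for its finitely many members would witness forceability at $\rho$. Note also that at a node of $U_p$, the type $p$ is forceable and no other type is.

Colour each node of length $l'$ with a type forceable at it, or with "blank" if there is none. Each $S_{e,i}$ has a non-null monochromatic subset. So does $X_\sigma$ for each $\sigma\in F(a)\setminus\{\sigma_0,\sigma_1\}$. Fix these subsets. There are fewer than $3k<k^2$ of them, so some type $p=(i,j)$ is not the colour of any of them.

Apply largeness to the chosen subsets of $S_{0,i}$, $S_{1,j}$ and the other $X_\sigma$. We obtain a successor $a'\in G$ of type $p$, none of whose relevant nodes has colour $p$.

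Take a sufficiently large level $h$. For every relevant $\rho\in a'$, the extensions of length $h$ at which $p$ is not forceable form a non-null set in $P[l',h]$. If $\rho$ is blank, this follows from $(\dagger)$ and properness. If $\rho$ has colour $p'\ne p$, it follows from the forceability of $p'$. So there is $a''\succeq a'$ in $G$, of level $h$, such that $p$ is forceable at none of its relevant nodes.

Put
$$G'=\{b\in G:b\succeq a''\text{ and }p\text{ is forceable at no relevant node of }b\}.$$
By $(\dagger)$, this set is $P^+$-good. It contains $a''$ and avoids the decidable open set
$$C=B\cup\{b:\text{some relevant node of }b\text{ lies in }U_p\}.$$
Hence $(P^+|a'',C)$ is a conservative extension.

For $T$ in its class, $T_{l'}=a'$ has type $p$, while no relevant node of $T$ lies in $U_p$. So no path $z$ of $T$ through a free node of $a$ satisfies $\Gamma^z=T$. ∎

### Making one path compute the tree

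**Lemma 10.** *Let $\xi$ be a node whose length is at most the level of the stem of $P$. Suppose every node of the stem extending $\xi$ is free. Suppose that, for every $T\in[P,B]$, the sequence $\Theta^T$ is a path of $T$ extending $\xi$.*

*Then there is an extension $(Q,B)$, whose configurations are configurations of $P$, such that for every $T\in[Q,B]$:*

1. *$T\le_T\Theta^T$;*
2. *at every level $l$ of $Q$, the $Q$-free nodes of $T_l$ are its $P$-free nodes other than $\Theta^T{\upharpoonright}l$.*

*Proof.* We build the blocks of $Q$ recursively, and choose a node $\sigma(a)\in a$ for each source $a$ that is reached. Put $\xi(a)=\xi$ for the stem, and $\xi(b)=\sigma(a)$ when $b$ is a successor of $a$. We maintain that $\Theta^T$ extends $\xi(a)$ for every $T\in[P,B]$ passing through $a$.

Suppose we have reached level $l$. By compactness there is $l'>l$ such that, in $P[l,l']$, the successors of each reached source $a$ are covered by the sets
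$$B\cup\{b:\Theta^b\supseteq\sigma\}\qquad(\sigma\in a,\ \sigma\supseteq\xi(a)).$$
Apply Lemma 2 to each reached source in turn. At a total cost of at most $s(l)^2$ in rank, we obtain a refinement and nodes $\sigma(a)\supseteq\xi(a)$ with
$$D_a\subseteq B\cup\{b:\Theta^b\supseteq\sigma(a)\}.$$
This maintains the inductive assumption.

Each $\sigma(a)$ extends $\xi$, so it is free in $a$. The remaining norm is at least $\mu(s(l)^3-s(l)^2)\ge2s(l)$. By Lemma 1 we can therefore choose non-null sets $S^a\subseteq X_{\sigma(a)}$ that are pairwise disjoint as $a$ ranges over the reached sources.

Keep only those $b\in D_a$ with $b\cap X_{\sigma(a)}\subseteq S^a$, restrict the obstacles accordingly, and remove $\sigma(a)$ from $F(a)$. The norm is preserved: to verify the new largeness requirement, apply the old one with $S^a$ at the node $\sigma(a)$.

All these choices can be made by search. The new blocks are consecutive, because $\sigma(b)$ extends $\sigma(a)$ whenever $b\in D_a$. They form a system $Q$ with constants $c+1$ and $w+1$. The set $B$ remains small, exactly as under regrouping.

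Let $T\in[Q,B]$ and $z=\Theta^T$. At each level $l$ of $Q$ we have $\sigma(T_l)=z{\upharpoonright}l$, which gives (2). If $l'$ is the next level, then $T_l$ is the unique source $a$ with $z{\upharpoonright}l'\in S^a$. This gives (1). ∎

## 5. Proof of Theorem B

For $T\in[P,B]$, call a path $z$ of $T$ *pinned in $P$* if $z{\upharpoonright}l$ is non-free in $T_l$ at every level $l$ of $P$. There are at most $w$ pinned paths. They form a $\Pi^0_1(T)$ class, so each is $T$-computable. A path that is not pinned is free at all sufficiently large levels, since freeness is inherited. In particular, conservative extensions do not change which paths are pinned.

### Construction

Let $(\Phi_e)$ and $(\Gamma_e)$ be effective lists of the functionals on trees and on paths. Define two further functionals.

* $\Psi_e^a$ is the longest binary initial segment of $\Phi_e^a$.
* $\Theta_e^a$ is the longest initial segment of $\Phi_e^a$ that is an initial segment of a node of $a$.

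The total $\Psi_e^T$ are exactly the $T$-computable sets. The total $\Theta_e^T$ are exactly the $T$-computable paths of $T$.

Start with $(P_0,\emptyset)$. At stage $e$ perform the following steps, writing $(P,B)$ for the current condition.

**Step 1.** Apply Lemma 7 to $\Phi_e$, $\Psi_e$ and $\Theta_e$.

**Step 2.** If $\Psi_e$ is total on the current class, apply Lemma 8 to it.

**Step 3.** Skip this step if $\Theta_e$ is nowhere total on the current class. Otherwise, let $G$ be the set of configurations at which $B$ is $P$-small. It is the union of all good sets avoiding $B$, so it is good. Consider the decidable open set
$$W=\{a:\Theta_e^a\text{ extends a free node of some configuration }b\preceq a\text{ of }P\}.$$

* If $G\cap W=\emptyset$, pass to $(P,B\cup W)$. Then $\Theta_e^T$ is pinned for every $T$ in the class.
* Otherwise advance to some $a\in G\cap W$, and let $\xi_e$ be a free node witnessing $a\in W$.

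**Step 4.** Advance the stem to a level at least $e$. Apply Lemma 9 successively to $\Gamma_0,\dots,\Gamma_e$.

**Step 5.** If $\xi_e$ was defined, apply Lemma 10 to $\Theta_e$ and $\xi_e$. Its hypotheses hold because the extensions in Step 4 are conservative.

The classes are nonempty, compact and nested, and the levels of the stems tend to infinity. So their intersection consists of a single tree $T$.

### Every $T$-computable path computes $T$

Initially there are no pinned paths. Only Step 5 changes the set of pinned paths. It adds just $\Theta_e^T$, which computes $T$ by Lemma 10. Hence every path that is ever pinned computes $T$. By Steps 3 and 5, every total $\Theta_e^T$ is pinned at the end of stage $e$.

### No other path computes $T$

Let $z$ be a path of $T$ with $z\not\le_T T$, and fix $i$.

Suppose first that $z$ extends $\xi_e$ for some $e\ge i$. Then $z$ passes through a free node of the stem throughout Step 4 of stage $e$. So $\Gamma_i^z\ne T$.

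Now suppose that $z$ extends no $\xi_e$ with $e\ge i$. At the start of stage $i$ the path $z$ is not pinned, since it is not $T$-computable. So for some $n$, it is free at all levels $l\ge n$ of that system. Conservative extensions preserve this property. So does every subsequent Step 5, which takes freeness only from nodes extending $\xi_e$. Thus at any stage $e\ge\max(i,n)$, the path $z$ passes through a free node of the stem when Lemma 9 is applied to $\Gamma_i$. Again $\Gamma_i^z\ne T$.

This proves assertion (2) of Theorem B.

### The degree is minimal and hyperimmune-free

The tree $T$ has continuum many paths, so some path is not $T$-computable. That path does not compute $T$. Hence $T$ is noncomputable.

Let $Y\le_T T$ be a noncomputable set. By Step 2, $Y$ enumerates an infinite subset of $T$. By Lemma 5, $Y$ computes $T$ or a path of $T$. In the second case the path is $T$-computable, so it computes $T$. In both cases $Y\equiv_T T$. Thus $T$ has minimal degree.

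If $\Phi_e^T$ is total, then by Step 1 the functional $\Phi_e$ is total on a computably bounded $\Pi^0_1$ class containing $T$. Effective compactness gives a computable bound for $\Phi_e^T$. Thus $T$ has hyperimmune-free degree.

### The number and complexity of the examples

Before each stage, advance until the stem has a free node and its level exceeds $c$. Lemma 1 gives two disjoint non-null sets above that node. By largeness, the stem has two distinct successors at which $B$ is small, and we may advance to either one. Different sequences of choices give different trees. So there are continuum many examples, and hence continuum many degrees.

Finally, one run of the construction can be carried out with oracle $\emptyset''$. Smallness of a decidable open set is $\Pi^0_1$. So is the assertion, for a fixed $a$ in Lemma 8, that $C_y$ is $P^+$-small at $a$ for some $y$. Therefore $\emptyset''$ decides the case distinctions in Lemma 7, Lemma 8 and Step 3. In the first case of Lemma 8, an index for $y$ is obtained from its singleton $\Pi^0_1$ class. In Lemma 9 it suffices to search for a type $p$, and an extension $a''$ of a successor of type $p$, at which the corresponding set $C$ is $P^+$-small. Advancing requires only $\emptyset'$, and the remaining searches are computable.

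Step 1 now shows that $\emptyset''$ decides which $\Phi_e^T$ are total. Hence $T''\equiv_T\emptyset''$. This completes the proofs of Theorems B and A. ∎

## 6. Strong reducibilities and complexity

The same example answers the analogous question in the truth-table and weak truth-table degrees, the setting of [5].

**Corollary.** *There is a set whose Turing, weak truth-table and truth-table degrees are each minimal and have the cupping property in their respective structures.*

*Proof.* Code the tree $T$ and its paths as sets of nodes. A Turing reduction of a set to a set of hyperimmune-free degree can be replaced by a truth-table reduction. Hence every noncomputable $Y\le_T T$ satisfies $Y\equiv_{tt}T$, which gives minimality.

Let $r$ be $tt$ or $wtt$, and suppose $X>_rT$. Then $X\not\le_T T$, since otherwise $X\le_{tt}T$. The path $z$ in the proof of Theorem A satisfies $z\oplus T\equiv_{tt}X\oplus T$, because the branching is computably bounded. It does not compute $T$. So $z<_rX$ and $z\oplus T\equiv_rX$. ∎

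By [5, 6], a degree consisting of anti-complex sets has a strong minimal cover. The degree $\mathbf a$ of Theorem A lies at the opposite extreme. It is fixed-point-free by Lewis's theorem [10]. Since it is hyperimmune-free, each of its members wtt-computes a diagonally noncomputable function, and so is complex in the sense of [8].
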